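\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\se}{\subseteq}

\title{Counting finite substructures of homogeneous structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic invariant of an infinite relational structure is the number $f(n)$ of its $n$-element substructures up to isomorphism. For homogeneous structures, the problem of finding the possible growth rates of $f(n)$ goes back to Cameron and Macpherson. In 1987, Macpherson showed that in a finite language there is a gap just below $2^{\Omega(n^2)}$.

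We determine all growth rates above this gap, up to a constant factor in the exponent. For every homogeneous structure in a finite relational language, $f(n)$ is $2^{O(n\log n)}$, $2^{\Theta(n^k)}$ or $2^{\Theta(n^k\log n)}$, where $k\ge2$ is an integer, and all these rates occur. The exponent $k$ is the least integer for which the structure is $k$-dependent in the sense of Shelah. The proof passes to the link of a vertex $k$ times and then counts the solutions of a constraint satisfaction problem, adapting a method of Balogh, Clemen and Mattos.
\end{abstract}

\section{Introduction}

\subsection{History}

A countably infinite relational structure $M$ is \emph{homogeneous} if every isomorphism between finite substructures extends to an automorphism. It is \emph{finitely homogeneous} if, in addition, its language is finite. By Fra\"iss\'e's theorem, such structures correspond to \emph{amalgamation classes}. These are the hereditary classes of finite structures, with arbitrarily large members, in which any two members can be glued along a common (possibly empty) substructure inside a third member. See~\cite{MacSurvey} for a survey.

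Let $f_M(n)$ be the number of isomorphism types of $n$-element substructures of $M$. This is also the number of orbits of $\mathrm{Aut}(M)$ on $n$-sets. Cameron~\cite{CamBook,CamCount} raised the problems of finding the growth rates of such orbit-counting sequences and of showing that they grow smoothly. For finitely homogeneous structures they take the following form.

\begin{problem}\label{prob}
Which growth rates can $f_M(n)$ have when $M$ is finitely homogeneous? In particular, does $\log\log f_M(n)/\log n$ converge, and to which values?
\end{problem}

Slow growth is well understood. Falque and Thi\'ery~\cite{FT} settled the polynomial range. Braunfeld~\cite{Braunfeld}, building on work of Simon~\cite{SimonFew}, described the subexponential range.

Much less is known about fast growth. If all relations have arity at most $r$, then trivially $f_M(n)=2^{O(n^r)}$. In 1987, Macpherson~\cite{MacRapid} proved that the independence property marks a gap. In the sharper form noted by Simon~\cite{SimonNIP}, every finitely homogeneous $M$ satisfies
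\[
f_M(n)=2^{O(n\log n)}\qquad\text{or}\qquad f_M(n)=2^{\Omega(n^2)}.
\]
At the other end, Terry~\cite{Terry} showed that a hereditary class of arity $r$ has either $2^{\Theta(n^r)}$ or at most $2^{n^{r-\eps}}$ members on $n$ vertices, where $\eps>0$ depends on the class. We know of no further general restriction above $2^{n^2}$. For instance, these results allow a homogeneous $3$-graph with growth $2^{\Theta(n^{5/2})}$ or $2^{\Theta(n^2\log\log n)}$.

There is a parallel question in model theory. Shelah~\cite{Shelah} introduced $k$-dependence, a higher-arity version of not having the independence property. He asked whether a $k$-dependent formula has at most $2^{cn^{k-1}}$ types over parameter sets of size $n$. Chernikov, Palac\'in and Takeuchi~\cite{CPT} proved the bound $2^{n^{k-\eps}}$ over products of $k$ sets of $n$ tuples. They also showed that for a single formula even the relaxed bound $2^{O(n^{k-1}\log n)}$ can fail.

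Sharp estimates are available for some hypergraph classes. Balogh, Clemen and Mattos~\cite{BCM} counted the $3$-graphs avoiding any given family of induced $4$-vertex subgraphs. Above $2^{O(n\log n)}$, the only rates in their classification are $2^{\Theta(n^2)}$, $2^{\Theta(n^2\log n)}$ and $2^{\Theta(n^3)}$. Their main upper bound comes from a recursion which reduces counting the links of an $a$-set to counting the links of an $(a+1)$-set. The last links are solutions of a constraint satisfaction problem, and there are few of them.

\subsection{Our results}

Our first theorem shows that the pattern found in~\cite{BCM} holds for all amalgamation classes in all arities. We always count equality among the relations of $M$, and $r\ge2$ is an upper bound on the arities. Logarithms are binary, and implicit constants may depend on $M$.

\begin{theorem}\label{thm:rates}
For every finitely homogeneous structure $M$ of arity at most $r$, one of the following holds.
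\begin{enumerate}
\item[$(a)$] $f_M(n)=2^{O(n\log n)}$;
\item[$(b)$] $f_M(n)=2^{\Theta(n^k)}$ for an integer $2\le k\le r$;
\item[$(c)$] $f_M(n)=2^{\Theta(n^k\log n)}$ for an integer $2\le k\le r-1$.
\end{enumerate}
\end{theorem}

Every rate in $(b)$ and $(c)$ occurs. The theorem also holds for labelled structures, since labelling changes the count by a factor of at most $n!$. Together with the results on slow growth, it answers the second question of Problem~\ref{prob} in the whole range.

\begin{corollary}\label{cor:limit}
If $M$ is finitely homogeneous and $f_M$ is unbounded, then $\log\log f_M(n)/\log n$ converges to $j$ or to $1-1/j$ for some positive integer $j$.
\end{corollary}

The exponent $k$ can be read off from the relations of $M$. Partition the argument positions of a relation $R$ into $k$ non-empty classes, and write it as $R(\bar x_1;\dots;\bar x_k)$. This partitioned relation \emph{encodes} a set $S\se[m]^k$ if there are tuples $\bar z_{i,j}$ in $M$, for $i\in[k]$ and $j\in[m]$, such that
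\[
R(\bar z_{1,j_1};\dots;\bar z_{k,j_k})\text{ holds}\iff (j_1,\dots,j_k)\in S.
\]
The \emph{dimension} of $M$ is the largest $k$ for which some partitioned relation encodes every subset of $[m]^k$ for every $m$. It is at most $r$, and equality shows that it is at least $1$. By quantifier elimination and the results of~\cite{CPT} on encoding hypergraphs and on Boolean combinations, it is the least $k$ for which the theory of $M$ is $k$-dependent. Our proofs do not use this equivalence.

Case $(a)$ of Theorem~\ref{thm:rates} is the case of dimension $1$, and in the other cases $k$ is the dimension. We get a matching statement for types. Let $\tau_M(n)$ be the maximum number of $1$-types over an $n$-element subset of $M$, that is, of orbits on $M$ of its pointwise stabiliser.

\begin{theorem}\label{thm:types}
If $M$ is finitely homogeneous of dimension $k$, then $\tau_M(n)$ is $2^{\Theta(n^{k-1})}$ or $2^{\Theta(n^{k-1}\log n)}$.
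\end{theorem}

Thus the relaxed form of Shelah's bound does hold in every $k$-dependent finitely homogeneous structure.

Both theorems follow from an upper bound, for which we need some notation. An \emph{atom} on a set $X$ of variables is an expression $R(x_1,\dots,x_t)$, where $R$ is a relation of $M$ and $x_1,\dots,x_t\in X$ are not necessarily distinct. An \emph{assignment} is any map $X\to M$. It induces a \emph{pattern} of truth values on each set $E$ of atoms on $X$. Let $h(E)$ be the logarithm of the number of patterns on $E$ induced by assignments. We write $h(n)$ for $h(E)$ when $E$ consists of all atoms on $n$ variables.

\begin{theorem}\label{thm:upper}
Let $M$ be finitely homogeneous of dimension $k$ and arity at most $r$. Then $h(n)=O(n^k\log n)$. If moreover $h(2rq)<q^k\log q$ for some positive integer $q$, then $h(n)=O(n^k)$.
\end{theorem}

The proof follows the scheme of~\cite{BCM}, but the recursion there cannot be used as it stands, because it charges the worst case for every link. For example, let every vertex carry a linear order of the other vertices. There are only $2^{\Theta(n^2\log n)}$ such structures. Yet if two vertices are consecutive in all the other orders, their common link can be chosen in $2^{n-2}$ ways. We therefore select a link by averaging, and use homogeneity to replace a whole class of variables by independent copies of the selected one.

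Section~\ref{sec:sharp} gives examples showing that Theorem~\ref{thm:rates} is best possible. Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}, and the other results are deduced from it in Section~\ref{sec:deduce}.

\section{Sharpness of Theorem~\ref{thm:rates}}\label{sec:sharp}

The examples in this section are standard. The first ones show that no rate can be removed from the list.

\begin{lemma}
For every $k\ge2$ there is a finitely homogeneous structure of arity $k$ with growth $2^{\Theta(n^k)}$, and one of arity $k+1$ with growth $2^{\Theta(n^k\log n)}$.
\end{lemma}

\begin{proof}
The finite $k$-graphs form an amalgamation class with $2^{\binom nk}$ members on $[n]$. For the second example, let every $(k-1)$-set carry a linear order of the remaining vertices, recorded by one relation of arity $k+1$. Two linear orders which agree on their intersection have a common extension. So we can glue two such structures by treating each $(k-1)$-set separately. The number of structures on $[n]$ is
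\[
\big((n-k+1)!\big)^{\binom n{k-1}}=2^{\Theta(n^k\log n)}.
\]
In both cases, dividing by $n!$ does not change the order of the exponent.
\end{proof}

Next we observe that homogeneity is needed.

\begin{lemma}
There is a countable structure $M$ with one ternary relation and $f_M(n)=2^{\Theta(n^{5/2})}$.
\end{lemma}

\begin{proof}
Consider the finite structures in which every vertex carries a $C_4$-free graph on the other vertices. This class is hereditary and closed under disjoint unions, so it is the class of finite substructures of a countable structure. There are $2^{\Theta(n^{3/2})}$ $C_4$-free graphs on $n-1$ vertices~\cite{KW}, and we choose $n$ of them independently.
\end{proof}

The language must also be finite.

\begin{claim}
There is a homogeneous structure $M$ with $f_M(n)=2^{\Theta(2^n)}$.
\end{claim}

\begin{proof}
The structures consisting of one $j$-graph for every $j\ge1$ form an amalgamation class with $2^{2^n-1}$ members on $[n]$.
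\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

We begin with two lemmas which do not involve $M$. Think of $\G\se\Sigma^I$ as the set of solutions of a constraint satisfaction problem with a finite set $I$ of variables and a finite alphabet $\Sigma$. A \emph{$q$-cube} of $\G$ consists of a set $I'\se I$, called its \emph{support}, and sets $Q_x\se\Sigma$ of size $q+1$ for $x\in I'$, such that every element of $\prod_{x\in I'}Q_x$ extends to a member of $\G$.

The first lemma is a list version of the Sauer--Shelah lemma. Bounds of this kind are known, see~\cite{DSS}, and the proof below follows Pajor~\cite{Pajor}. If $\Sigma=\{0,1\}$, $q=1$ and every pair of variables is constrained, it gives the bound $|I|+1$ used in~\cite{BCM}.

\begin{lemma}\label{lem:csp}
For every integer $q\ge1$, a family $\G\se\Sigma^I$ has at least $|\G|/q^{|I|}$ $q$-cubes.
\end{lemma}

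\begin{proof}
We use induction on $|I|$, the case $I=\emptyset$ being clear. Fix $x\in I$. For $\sigma\in\Sigma$, let $\G_\sigma$ consist of the restrictions to $I\setminus\{x\}$ of the members of $\G$ with value $\sigma$ at $x$.

Suppose that $C$ is a $q$-cube of exactly $\nu\ge1$ of the families $\G_\sigma$. Then $C$ is a $q$-cube of $\G$, and it extends in $\binom\nu{q+1}$ ways to a $q$-cube of $\G$ with $x$ added to the support. We have $1+\binom\nu{q+1}\ge\max\{1,\,1+\nu-q\}\ge\nu/q$. Summing over $C$ and applying the induction hypothesis, we find at least
\[
\frac1q\sum_{\sigma\in\Sigma}\frac{|\G_\sigma|}{q^{|I|-1}}=\frac{|\G|}{q^{|I|}}
\]
$q$-cubes of $\G$.
\end{proof}

For a family $\F$ of subsets of a finite set $X$ and for $Y\se X$, let $\F|_Y=\{F\cap Y:F\in\F\}$. We use the shifting theorem of Alon~\cite{Alon} and Frankl~\cite{Frankl}: there is a family $\Delta$ of subsets of $X$, closed under taking subsets, such that
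\begin{equation}\label{eq:shift}
|\Delta|=|\F|\qquad\text{and}\qquad \big|\{F\in\Delta:F\se Y\}\big|\le\big|\F|_Y\big|\quad\text{for all }Y\se X.
\end{equation}

The second lemma finds a fairly small set of coordinates which keeps a constant proportion of $\log|\F|$. Passing to a shattered set instead would lose a logarithmic factor. The proof is a simple argument with fingerprints and containers, in the spirit of~\cite{KW,BMS,ST}.

\begin{lemma}\label{lem:sparse}
Let $L\ge2$ and $J,t\ge1$ be integers. Let $\F$ be a family of subsets of $X$ with $|X|\le L^J$ and $|\F|\ge L^{J^2t}$. Then there is $Y\se X$ with $|Y|\le tL^2$ and $\big|\F|_Y\big|\ge L^t$.
\end{lemma}

\begin{proof}
Take $\Delta$ as in~\eqref{eq:shift}, and let $d(Y)$ be the number of members of $\Delta$ contained in $Y$. If the lemma fails, then $d(Y)<L^t$ whenever $|Y|\le tL^2$. We show that every $Y\se X$ with $|Y|>tL^2$ then has a subset $Y'$ with
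\begin{equation}\label{eq:container}
|Y'|\le|Y|/L\qquad\text{and}\qquad d(Y)\le L^{Jt}d(Y').
\end{equation}

For $S\se Y$ with $|S|\le t$, let $\mu(S)$ be the proportion of members of $\Delta$ among the $t$-subsets of $Y$ containing $S$. Call such a set $S$ \emph{light} if $\mu(S)<L^{|S|-t}$. A set of size $tL^2$ has at least $L^{2t}$ subsets of size $t$, and fewer than $L^t$ of them are in $\Delta$. By averaging, the empty set is light.

For a light $S$ with $|S|<t$, let $C(S)$ be the set of $y\in Y\setminus S$ for which $S\cup\{y\}$ is not light. Since $\mu(S)$ is the average of $\mu(S\cup\{y\})$ over $y\in Y\setminus S$, Markov's inequality gives $|C(S)|\le|Y|/L$.

Now let $F\in\Delta$ with $F\se Y$, and let $S$ be a maximal light subset of $F$. Every $t$-subset of $F$ has $\mu=1$, so $|S|<t$. By maximality, $F\setminus S$ is contained in $C(S)$, and it belongs to $\Delta$. Hence $d(Y)\le\sum_S d(C(S))$, where the sum is over light sets of size less than $t$. There are at most $|Y|^t\le L^{Jt}$ terms, which proves~\eqref{eq:container}.

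Starting from $X$, at most $J-1$ applications of~\eqref{eq:container} lead to a set of size at most $tL^2$. Therefore $|\F|=d(X)<L^{Jt(J-1)}L^t\le L^{J^2t}$, a contradiction.
\end{proof}

From now on, $M$ is a finitely homogeneous structure of dimension $k$. If there is an integer $q$ with $h(2rq)<q^k\log q$, we fix one and set $\lambda(n)=1$. Otherwise we set $\lambda(n)=\log n$. Our aim is to show that $h(n)=O(n^k\lambda(n))$.

There are only finitely many partitioned relations. So we can fix $m\ge2$, with $m\ge q$ if $q$ exists, such that
\begin{equation}\label{eq:m}
\text{no relation partitioned into $k+1$ classes encodes every subset of $[m]^{k+1}$.}
\end{equation}

The function $E\mapsto h(E)$ is monotone and subadditive, and it is invariant under renaming the variables. Let $V$ and $W$ be disjoint sets of $n$ and $\lfloor w\rfloor$ variables, and define
\[
h_s(n,w):=h\big(\{\text{atoms on $V\cup W$ with at most $s$ distinct variables from $V$}\}\big).
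\]
This is non-decreasing in $n$ and $w$, and $h(n)\le h_r(n,w)$. We will bound $h_s$ by induction on $s$, with $w$ a small multiple of $n$.

The next two lemmas concern disjoint sets of variables $V_1,\dots,V_s,W$, where $s\ge1$ and $|V_i|=n$ for all $i$. An atom on their union is \emph{transversal} if it contains exactly one variable from each $V_i$, possibly in several positions. For a set $E$ of transversal atoms and $v\in V_j$, the \emph{link} $E(v)$ is the set of atoms of $E$ containing $v$. Write $e[v\to v']$ for the atom obtained from $e$ by replacing $v$ with $v'$, and let
\[
E^v:=\{e[v\to v']:e\in E(v),\ v'\in V_j\}.
\]
Then $|E^v|=n|E(v)|$. We call $E$ \emph{symmetric in $V_j$} if $E^v=E$ for all $v\in V_j$. For $v\in V_j$, the set $E^v$ is symmetric in $V_j$, and also in every other class in which $E$ is symmetric.

The operation $E\mapsto E^v$ is an analogue of Zykov symmetrisation~\cite{Zykov}. The following lemma shows that, for a suitable $v$, it decreases neither $h(E)$ nor $h(E)/|E|$ by much. It takes the place of the recursion on links in~\cite{BCM}, and it is the only step of this section which uses homogeneity.

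\begin{lemma}\label{lem:link}
Let $E$ be a non-empty set of transversal atoms, let $j\in[s]$ and let $u\in[n]$. If $h(E)\ge2h_{s-1}(sn,|W|+su)$, then there is $v\in V_j$ such that
\[
h(E^v)\ge\frac14\Big(\frac un\Big)^{s-1}\Big(1+\frac{|E^v|}{|E|}\Big)h(E).
\]
\end{lemma}

\begin{proof}
For each pattern on $E$, fix an assignment of $V_1\cup\dots\cup V_s\cup W$ inducing it. Choose one of these assignments uniformly at random. Every atom becomes a random bit, and we write $\HH(F)$ for the joint entropy of a set $F$ of atoms. Thus $\HH(F)\le h(F)$ for every $F$, and $\HH(E)=h(E)$.

Let $U$ be a union of $u$-subsets $U_i\se V_i$, one for each $i\ne j$. For $e\in E$, let $g(e)$ be the set of the $s-1$ variables of $e$ in $\bigcup_{i\neq j}V_i$. Define
\begin{align*}
E_U&:=\{e\in E:g(e)\se U\},\\
T_U&:=\{\text{atoms on }U\cup W\},\\
S_U&:=\{\text{atoms with at most $s-1$ distinct variables outside }U\cup W\}.
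\end{align*}
By assumption $\HH(S_U)\le h(E)/2$, and so $\HH(E\mid S_U)\ge h(E)/2$.

We first find $U$ for which $\HH(E_U\mid T_U)$ is large. Choose the sets $U_i$ uniformly and independently, so that each $e\in E$ lies in $E_U$ with probability $p:=(u/n)^{s-1}$. Given $U$ and $e$, form $U^e$ as follows: whenever the variable of $g(e)$ in $V_i$ is missing from $U_i$, put it in place of a uniformly random element of $U_i$. By symmetry, $U^e$ is distributed as $U$ conditioned on $g(e)\se U$. Moreover $U^e\se U\cup g(e)$, and hence $T_{U^e}\se S_U$.

Order $E$, and let $E_{<e}$ be the set of atoms before $e$. We apply the chain rule as in the proof of Shearer's inequality~\cite{CGFS}. Below, entropies are computed for fixed $U$ and $U^e$, and expectations are over these sets. Since conditioning does not increase entropy,
\begin{align*}
\EE\,\HH(E_U\mid T_U)
&\ge\EE\sum_{e\in E_U}\HH(e\mid E_{<e},T_U)
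=p\sum_{e\in E}\EE\,\HH(e\mid E_{<e},T_{U^e})\\
&\ge p\sum_{e\in E}\EE\,\HH(e\mid E_{<e},S_U)
=p\,\EE\,\HH(E\mid S_U)\ge\frac{p\,h(E)}2=:\beta.
\end{align*}
So we can fix $U$ and a pattern $\pi$ on $T_U$ such that the assignments inducing $\pi$ induce at least $2^\beta$ patterns on $E_U$.

For $v\in V_j$, let $2^{\beta_v}$ be the number of patterns which these assignments induce on the link $E_U(v)$. The links partition $E_U$, so $\sum_{v\in V_j}\beta_v\ge\beta$. As $\sum_{v\in V_j}(1/n+|E(v)|/|E|)=2$, some $v\in V_j$ satisfies
\begin{equation}\label{eq:goodv}
\beta_v\ge\frac\beta2\Big(\frac1n+\frac{|E(v)|}{|E|}\Big).
\end{equation}

Fix an assignment $\alpha_0:U\cup W\to M$ inducing $\pi$. If $\alpha$ is any assignment inducing $\pi$, then $\alpha(x)\mapsto\alpha_0(x)$, for $x\in U\cup W$, is an isomorphism between finite substructures. Here we use that $T_U$ contains the equality atoms. This isomorphism extends to an automorphism of $M$. All variables of the atoms in $E_U(v)$ lie in $U\cup W\cup\{v\}$. Consequently, each of the $2^{\beta_v}$ patterns on $E_U(v)$ is induced by $\alpha_0$ together with a suitable value of $v$.

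We may give one of these $2^{\beta_v}$ values to each of the $n$ variables of $V_j$ independently, and assign the remaining variables arbitrarily. Different choices induce different patterns on $E^v$. Thus $h(E^v)\ge n\beta_v$, and the lemma follows from~\eqref{eq:goodv}.
\end{proof}

After $k$ applications of Lemma~\ref{lem:link}, we reach a set which is symmetric in $k$ classes. For such sets we can count the patterns directly.

\begin{lemma}\label{lem:base}
There are $\delta,K_0>0$ such that the following holds for all large $n$. Let $k\le s\le r$ and $|W|\le n$, and let $E$ be a set of transversal atoms which is symmetric in $V_1,\dots,V_k$. If $h(E)\ge n^{-\delta}|E|$, then $h(E)\le K_0n^k\lambda(n)$.
\end{lemma}

\begin{proof}
The \emph{shape} of a transversal atom consists of its relation symbol and, for each $i\in[k]$, the set of positions occupied by its variable from $V_i$. The number of shapes is bounded in terms of $M$. Fix $b\ge m$ such that any $b$ transversal atoms include $m$ of the same shape, and set
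\[
\delta:=\frac1{10bm^{k-1}}\qquad\text{and}\qquad K_0:=b\log m+1.
\]

Let $I:=V_1\times\dots\times V_k$, and call its elements \emph{cells}. A \emph{box of side $m$} is a product of $m$-subsets of $V_1,\dots,V_k$. Erd\H{o}s~\cite{Erdos} proved that, for $k\ge2$ and large $N$, every $k$-graph with $N$ vertices and at least $N^{k-1/m^{k-1}}$ edges contains a complete $k$-partite $k$-graph with classes of size $m$. Since $5b\delta=1/(2m^{k-1})$, for large $n$
\begin{equation}\label{eq:box}
\text{every set of at least $n^{k-5b\delta}$ cells contains a box of side $m$.}
\end{equation}
For $k=1$ this is trivial.

Fix a cell $(v_1,\dots,v_k)$, and let $D$ be the set of atoms of $E$ containing $v_1,\dots,v_k$. Since $E$ is symmetric in $V_1,\dots,V_k$, substituting other cells for $(v_1,\dots,v_k)$ identifies $E$ with $I\times D$. We will prove, without the assumption $h(E)\ge n^{-\delta}|E|$, that
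\begin{equation}\label{eq:smallD}
h(I\times D)\le K_0n^k\lambda(n)\qquad\text{whenever }|D|\le n^{2\delta}.
\end{equation}
This suffices. Indeed, a larger $D$ splits into at most $3|D|n^{-2\delta}$ parts of size at most $n^{2\delta}$. Subadditivity then gives $h(E)\le3K_0\lambda(n)n^{-2\delta}|E|<n^{-\delta}|E|$, against the assumption.

So let $|D|\le n^{2\delta}$. View the patterns on $E$ as subsets of $E$, and take $\Delta$ as in~\eqref{eq:shift}. Then $|\Delta|=2^{h(E)}$, and every $F\se E$ contains at most $2^{h(F)}$ members of $\Delta$. In particular, all $2^{|F|}$ patterns occur on each $F\in\Delta$.

Call a cell $x$ \emph{heavy} for $F\in\Delta$ if $F$ has at least $b$ elements in $\{x\}\times D$. We claim that every $F\in\Delta$ has fewer than $n^{k-3\delta}$ heavy cells. Otherwise, some $b$-set $D'\se D$ satisfies $\{x\}\times D'\se F$ for at least $n^{k-3\delta-2b\delta}\ge n^{k-5b\delta}$ cells $x$. By~\eqref{eq:box}, these cells contain a box $B=B_1\times\dots\times B_k$ of side $m$. Choose distinct $e_1,\dots,e_m\in D'$ of the same shape, with relation symbol $R$. Then all patterns occur on $B\times\{e_1,\dots,e_m\}$.

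The common shape gives $k$ classes of positions of $R$. The remaining positions form one more class, which is non-empty because $e_1\ne e_2$. Given an assignment, for $i\le k$ let $\bar z_{i,j}$ be the constant tuple with the value of the $j$th variable of $B_i$. Let $\bar z_{k+1,j}$ list the values in the remaining positions of $e_j$. As the assignment varies, these tuples show that $R$ encodes every subset of $[m]^{k+1}$. This contradicts~\eqref{eq:m} and proves the claim.

The part of $F$ lying over heavy cells thus has at most $n^{k-\delta}$ elements, and it can be chosen in $2^{o(n^k)}$ ways. The rest of $F$ is a union of $b$ members of $\Delta$, each with at most one element over every cell. Let $\G$ be the family of all such members. We regard them as functions $I\to D\cup\{*\}$, where $*$ means that there is no element over the cell. Then
\begin{equation}\label{eq:layers}
h(E)\le b\log|\G|+o(n^k).
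\end{equation}
As $|D|+1\le n$, we have $\log|\G|\le n^k\log n$. This proves~\eqref{eq:smallD} when $\lambda(n)=\log n$.

Now let $\lambda(n)=1$, and suppose that $\G$ has a $q$-cube whose support has at least $n^{k-\delta}$ cells. Each set $Q_x$ contains a $q$-subset of $D$, and $D$ has at most $n^{2b\delta}$ such subsets. By~\eqref{eq:box} and $q\le m$, there are a box $B$ of side $q$ and a $q$-set $D'\se D$ with $D'\se Q_x$ for all $x\in B$. Since $\Delta$ is closed under taking subsets, it contains the graph of every function $B\to D'$. Hence $h(B\times D')\ge q^k\log q$. But the atoms of $B\times D'$ involve at most $kq+rq\le2rq$ variables, which contradicts the choice of $q$.

Every $q$-cube of $\G$ is therefore described by fewer than $n^{k-\delta}$ pairs $(x,Q_x)$, out of at most $n^{k+q+1}$ possible pairs. So $\G$ has $2^{o(n^k)}$ $q$-cubes, and Lemma~\ref{lem:csp} gives $\log|\G|\le n^k\log q+o(n^k)$. Together with~\eqref{eq:layers}, this proves~\eqref{eq:smallD}.
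\end{proof}

We now put the lemmas together. The resulting bound involves $h$ itself, through
\[
\rho(n):=\max_{1\le\ell\le n}\frac{h(\ell)}{\ell^k},
\]
but with a coefficient which can be made arbitrarily small.

\begin{corollary}\label{cor:induction}
Let $k-1\le s\le r$. For every integer $a\ge1$ and every $\eps>0$ there are $\gamma\in(0,1]$ and $K>0$ such that, for all large $n$,
\[
h_s(an,\gamma n)\le n^k\big(\eps\rho(n)+K\lambda(n)\big).
\]
\end{corollary}

\begin{proof}
We use induction on $s$. Let $s=k-1$, $\gamma\le1/k$ and $w=\lfloor\gamma n\rfloor$. Split the $an$ variables of $V$ into at most $2an/w$ blocks of size at most $w$. Every atom with at most $k-1$ variables from $V$ lies on the union of $W$ and $k-1$ blocks. Such a union has at most $kw\le n$ variables, so
\[
h_{k-1}(an,\gamma n)\le\Big(\frac{2an}w\Big)^{k-1}(kw)^k\rho(n)\le(2a)^{k-1}k^k\gamma\, n^k\rho(n).
\]
It is enough to take $\gamma$ small.

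Now let $s\ge k$. We first choose the constants. Take $\delta$ and $K_0$ from Lemma~\ref{lem:base}, and set $J:=\lceil4(r+1)/\delta\rceil$ and $c_0:=1/(4J^2)$. For $j=1,\dots,k$ in turn, let $\gamma_j$ and $K_j$ be given by the induction hypothesis for $s-1$, applied with $sa$ and $c_{j-1}\eps/2$ in place of $a$ and $\eps$. Then set
\[
c_j:=\frac14\Big(\frac{\gamma_j}{4sa}\Big)^{s-1}c_{j-1}.
\]
Let $\gamma:=\min_j\gamma_j/2$. Choose $K$ so that $c_kK>2a^kK_0$ and $c_{j-1}K\ge2K_j$ for all $j\in[k]$. Writing $\Lambda:=n^k(\eps\rho(n)+K\lambda(n))$, we have for large $n$
\begin{equation}\label{eq:lower}
h_{s-1}(san,\gamma_jn)\le c_{j-1}\Lambda/2\qquad\text{for all }j\in[k].
\end{equation}

Suppose that $n$ is large and $h_s(an,\gamma n)>\Lambda$. Let $|V|=an$ and $|W|=\lfloor\gamma n\rfloor$. By~\eqref{eq:lower} and subadditivity, there are more than $2^{\Lambda/2}$ patterns on the atoms with exactly $s$ distinct variables from $V$. Let $V_1,\dots,V_s$ be disjoint copies of $V$. Each of these atoms becomes transversal if we replace its $s$ variables from $V$ by their copies in $V_1,\dots,V_s$, respectively. Its truth value is preserved if every copy gets the value of the original variable. Hence the set $X$ of all transversal atoms has $h(X)>\Lambda/2$.

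Let $L:=\lceil n^{\delta/4}\rceil$ and $t:=\lfloor\Lambda/(2J^2\log L)\rfloor$. For large $n$ we have $|X|\le n^{r+1}\le L^J$ and $t\ge1$. In particular, $t\log L\ge c_0\Lambda$. Lemma~\ref{lem:sparse}, applied to the patterns on $X$, gives $E_0\se X$ with $|E_0|\le tL^2\le\Lambda L^2$ and $h(E_0)\ge c_0\Lambda$.

We construct sets $E_1,\dots,E_k$ of transversal atoms such that $E_j$ is symmetric in $V_1,\dots,V_j$ and
\begin{equation}\label{eq:invariant}
h(E_j)\ge c_j\Lambda\qquad\text{and}\qquad h(E_j)\ge c_j|E_j|/L^2.
\end{equation}
Both inequalities hold for $j=0$. Given $E_{j-1}$, put $u:=\lfloor\gamma_jn/(2s)\rfloor$. Then $u\ge\gamma_jn/(4s)$ and $|W|+su\le\gamma_jn$. By~\eqref{eq:lower} and~\eqref{eq:invariant}, Lemma~\ref{lem:link} applies to $E_{j-1}$, with classes of size $an$. It gives $v\in V_j$ such that $E_j:=(E_{j-1})^v$ satisfies
\[
h(E_j)\ge\frac{c_j}{c_{j-1}}\Big(1+\frac{|E_j|}{|E_{j-1}|}\Big)h(E_{j-1}).
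\]
This implies both inequalities in~\eqref{eq:invariant}.

Finally, $L^2=O(n^{\delta/2})$, so $h(E_k)\ge(an)^{-\delta}|E_k|$ for large $n$. Lemma~\ref{lem:base} now yields
\[
h(E_k)\le K_0(an)^k\lambda(an)\le2a^kK_0n^k\lambda(n)<c_k\Lambda,
\]
which contradicts~\eqref{eq:invariant}.
\end{proof}

To finish the proof of Theorem~\ref{thm:upper}, apply Corollary~\ref{cor:induction} with $s=r$, $a=1$ and $\eps=1/2$. We obtain $K$ and $n_0$ such that
\[
\frac{h(\ell)}{\ell^k}\le\frac{\rho(\ell)}2+K\lambda(\ell)\le\frac{\rho(n)}2+K\lambda(n)\qquad\text{whenever }n_0\le\ell\le n.
\]
Taking the maximum over $\ell$ gives $\rho(n)\le\max\{\rho(n_0),\,2K\lambda(n)\}$. Therefore $h(n)\le n^k\rho(n)=O(n^k\lambda(n))$. \qed

\section{Proof of Theorems~\ref{thm:rates} and~\ref{thm:types}}\label{sec:deduce}

We keep $M$, $k$ and $\lambda$ as in Section~\ref{sec:upper}. The matching lower bound on $h(n)$ is immediate from the definitions.

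\begin{claim}\label{cl:h}
We have $h(n)=\Theta(n^k\lambda(n))$.
\end{claim}

\begin{proof}
The upper bound is Theorem~\ref{thm:upper}. For the lower bound, take a partitioned relation witnessing the dimension, and introduce $\ell$ tuples of new variables for each of its $k$ classes. This uses at most $r\ell$ variables and gives $\ell^k$ atoms on which all patterns occur. Hence $h(n)\ge\lfloor n/r\rfloor^k$, which suffices when $\lambda(n)=1$. Otherwise $h(2rq)\ge q^k\log q$ for every $q$, and we take $q=\lfloor n/(2r)\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rates}]
Enumerations of non-isomorphic $n$-element substructures induce different patterns on the atoms on $n$ variables. Conversely, the image of an assignment of $n$ variables lies in an $n$-element substructure. So its pattern is induced by one of the $n^n$ maps into one of $f_M(n)$ fixed representatives. Thus
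\[
h(n)-n\log n\le\log f_M(n)\le h(n).
\]
If $k=1$, Claim~\ref{cl:h} gives $(a)$. If $k\ge2$, it gives $\log f_M(n)=\Theta(n^k\lambda(n))$. There are only $O(n^r)$ atoms on $n$ variables, so $\lambda(n)=\log n$ forces $k\le r-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
By homogeneity, two tuples induce the same pattern on all atoms exactly when they lie in the same orbit of $\mathrm{Aut}(M)$. The function $\tau_M$ is non-decreasing. Revealing an $n$-tuple one entry at a time therefore gives $h(n)\le n\log\tau_M(n)$.

In the other direction, fix an $n$-set whose pointwise stabiliser has $\tau_M(n)$ orbits. Append $n$ further entries, choosing their orbits independently. This gives $h(2n)\ge n\log\tau_M(n)$. By Claim~\ref{cl:h}, $\log\tau_M(n)=\Theta(n^{k-1}\lambda(n))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
In cases $(b)$ and $(c)$ of Theorem~\ref{thm:rates} the limit is $k$, so assume $(a)$. Let $\phi$ be the golden ratio. If $f_M(n)\ge\phi^n/P(n)$ for some positive polynomial $P$ and all large $n$, then the limit is $1$. Otherwise, by \cite[Theorem~1.6]{SimonFew} and \cite[Theorems~1.1 and~1.3]{Braunfeld}, one of the following holds for a positive integer $j$:
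\[
f_M(n)=\Theta(n^j),\qquad \log f_M(n)=\Theta(n^{1-1/j}),\qquad \log f_M(n)=\Theta\big(n/(\log^{(i)}n)^{1/j}\big).
\]
Here $\log^{(i)}$ is an iterated logarithm. The limit is $0$, $1-1/j$ and $1$, respectively.
\end{proof}

\section{Concluding Remarks}

Cameron~\cite[Question~3.1]{CamAround} asks what distinguishes finitely homogeneous structures among all structures with finitely many orbits on $n$-sets. He records the necessary condition that $\log f_M(n)$ is bounded by a polynomial. Theorem~\ref{thm:rates} strengthens this condition considerably. We do not know whether it extends to first-order reducts of finitely homogeneous structures, since our induction needs a bound on the arity.

We have not determined the constant in the exponent. For dimension $k\ge2$, the natural next question is whether
\[
\lim_{n\to\infty}\frac{\log f_M(n)}{n^k\lambda(n)}
\]
always exists. Lemmas~\ref{lem:sparse} and~\ref{lem:link} both lose constant factors, so our argument does not decide this.

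\end{document}
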